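\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\calO}{\mathcal O}
\newcommand{\calC}{\mathcal C}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calL}{\mathcal L}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\nis}{\mathrm{Nis}}
\newcommand{\zar}{\mathrm{Zar}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\ZF}{\mathbb Z\mathrm F}
\DeclareMathOperator{\coker}{coker}
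\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Strict homotopy invariance via finite supports]{Strict homotopy invariance via finite supports and induction on dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Druzhinin's theorem that, over an arbitrary field, the Nisnevich and Zariski cohomologies of an $\A^1$-invariant quasi-stable framed linear presheaf coincide and are $\A^1$-invariant. Transfers enter through an explicit formula on \'etale neighbourhoods in the relative affine line, and are needed only in degrees $0$ and $1$. The higher degrees follow from Gabber's presentation lemma by induction on dimension. The same induction proves, over any field, Morel's theorem that strongly $\A^1$-invariant abelian sheaves are strictly $\A^1$-invariant.
\end{abstract}

\maketitle
\tableofcontents

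\section{Introduction}

Motivic homotopy theory \cite{MV} imposes two conditions on presheaves, Nisnevich descent and $\A^1$-invariance, and enforcing one of them can destroy the other. Voevodsky's theory of motives and the Garkusha--Panin theory of framed motives \cite{GPmot} rest on the fact that, in the presence of transfers, Nisnevich localisation preserves $\A^1$-invariance. For a long time this was known only over a perfect field, or after inverting the characteristic. Druzhinin \cite{Dru} removed both restrictions. This article gives a new and much shorter proof of his result.

\begin{theorem*}[Theorem \ref{th:main}]
Let $k$ be any field and $F$ an $\A^1$-invariant quasi-stable framed linear presheaf over $k$. For all $X\in\Sm_k$ and $n\in\mathbb Z$, the canonical maps
\[
H^n_\nis(X,F_\nis)\to H^n_\nis(X\times\A^1,F_\nis),\qquad
H^n_\zar(X,F_\zar)\to H^n_\nis(X,F_\nis)
\]
are isomorphisms. Hence the presheaves $H^n_\zar(-,F_\zar)$ are $\A^1$-invariant as well.
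\end{theorem*}

\subsection{Strict homotopy invariance theorems}

For finite correspondences over a perfect field the result is due to Voevodsky \cite[Theorem 5.6]{Voe}. Garkusha and Panin \cite{GP} proved the framed version over infinite perfect fields of characteristic different from $2$, and the remaining perfect fields were treated in \cite{DP,DK,EHKSY}. Bachmann's notes \cite{BacFr}, see also \cite[\S5]{BE}, give an exposition of the perfect case. Over an imperfect field of characteristic $p$, the statement with $\mathbb Z[1/p]$-coefficients reduces to the perfect closure. This was shown by Suslin \cite{Sus} for finite correspondences, and recently by Garkusha \cite{Gar} for framed ones.

The only earlier proof of the full statement known to us is that of \cite{Dru}. It introduces several subtopologies of the Nisnevich topology and constructs transfers on their cohomologies. It then combines \'etale excision, quoted from \cite{DP}, with a moving lemma for compactified correspondences over one-dimensional bases, which controls the cohomologies at infinity of the affine line.

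The proof below needs no auxiliary topologies, no transfers on sheafifications or cohomologies, and no moving lemma over a base. It uses neither the perfect case nor the known injectivity and excision theorems for framed presheaves; what we need of this kind is proved here. Apart from textbook facts, the one external input is Gabber's presentation lemma over a field, stated as Theorem \ref{th:Gabber}. We do not reprove the further results of \cite{Dru} on schemes over one-dimensional bases.

\subsection{Key criterion and an application}

Write $H^n_\fin(\A^1_V,M)$ for the Nisnevich cohomology with supports in closed subsets that are finite over $V$. The main step is the following statement, in which transfers do not appear.

\begin{theorem*}[Theorem \ref{th:criterion}]
Let $M$ be an $\A^1$-invariant Nisnevich sheaf of abelian groups on $\Sm_k$. Suppose that $H^1_\fin(\A^1_V,M)\to H^1_\nis(\A^1_V,M)$ is zero whenever $V$ is the henselisation of a smooth scheme at a point. Then the presheaves $H^n_\nis(-,M)$ are $\A^1$-invariant and agree with $H^n_\zar(-,M)$.
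\end{theorem*}

\begin{corollary*}[Corollary \ref{cor:Morel}]
Over any field, a strongly $\A^1$-invariant sheaf of abelian groups is strictly $\A^1$-invariant.
\end{corollary*}

Over a perfect field the corollary is Morel's theorem \cite[Theorem 5.46]{Mor}, proved there by means of the Rost--Schmid complex; see also \cite{BacMor,Ayo}. We do not know a reference for imperfect fields.

\subsection{Strategy and plan of the proof}

Let $V$ be henselian local of dimension $d$. By Weierstrass preparation, for $n\geq2$ the group $H^n_\fin(\A^1_V,M)$ is a sum of groups $H^{n-1}_\nis(W',M)$, where the $W'$ are \emph{local schemes of the same dimension $d$}. Suppose that $M$ has no higher cohomology on local schemes of dimension at most $d$. Then only degree one matters, and the hypothesis of the criterion shows that, over any base of dimension at most $d$, every class with finite support is pulled back from the base. By Gabber's lemma, each class of positive degree on a local scheme of dimension $d+1$ comes from such a class, so the induction continues. A second application of Gabber's lemma, with everything multiplied by $\A^1$, gives homotopy invariance. No support is ever required to be smooth, which is why perfectness plays no role.

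To check the hypotheses for $M=F_\nis$ we use an analogue of the Cauchy integral formula. On an \'etale neighbourhood of a divisor $Z\subset\A^1_S$ finite over $S$, it splits a section with a pole along $Z$ into a section on $\A^1_S-Z$ and a section without a pole.

Several ideas are borrowed. The use of supports finite over a henselian base in this problem comes from the cohomologies ``out of infinity'' of \cite{Dru}. Effacing classes by the presentation lemma, also after multiplication by a fixed variety, is the method of \cite{Gab,CHK}. Proposition \ref{prop:excision} is a form of the injectivity and excision theorems of \cite{Voe,GP,DP}. From these works we take the interpolation of functions on a relative curve, and the way $\A^1$-invariance of $F_\nis$ is deduced. As far as we know, the induction above and the explicit form of the excision argument are new.

Section \ref{sect:framed} defines the transfers we use. Section \ref{sect:excision} proves excision and treats degree zero, and Section \ref{sect:fin} treats degree one. Section \ref{sect:criterion} proves the criterion, and Section \ref{sect:main} concludes. The appendices contain the presentation lemma, a lemma on line bundles, and two framed homotopies.

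\subsection{Conventions}

\subsubsection{Schemes}
The field $k$ is arbitrary, and $\Sm_k$ is the category of smooth separated $k$-schemes of finite type. We write $X_x$ and $X^h_x$ for the local scheme at $x$ and its henselisation, and $Z(g)$ for the vanishing locus of $g$. The coordinate on $\A^1_S$ is $t$, and $\lambda$ is the parameter of homotopies.

An \emph{\'etale neighbourhood} of a closed subscheme $Z\subset X$ is an \'etale morphism $X'\to X$ that is an isomorphism over $Z$. We denote the preimage of $Z$ again by $Z$. A lift of $Z$ to a separated \'etale $X$-scheme is open and closed in the preimage of $Z$, so deleting the rest of the preimage gives an \'etale neighbourhood.

\subsubsection{Presheaves and cohomologies}
Presheaves take values in abelian groups. They are extended by colimits to \emph{essentially smooth} schemes, that is, noetherian filtered limits of smooth schemes along affine \'etale morphisms. Cohomology without a subscript is Nisnevich cohomology. We use freely that it commutes with such limits, that it vanishes in positive degrees on henselian local schemes, and that $H^*_Z$ does not change on passing to an \'etale neighbourhood of $Z$. A presheaf and its Nisnevich sheafification agree on henselian local schemes, in particular on fields.

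\section{Framed presheaves and transfers on curves}\label{sect:framed}

\subsection{Framed presheaves}
We recall the definitions from \cite{GP,GPmot}. A \emph{framed correspondence} of level $n$ from $T$ to $Y$ consists of a closed subset $D\subset\A^n_T$ finite over $T$, an \'etale neighbourhood $E$ of $D$, an $n$-tuple of functions on $E$ with common zero set $D$, and a morphism $E\to Y$. These data are taken up to refinement of $E$. The correspondence $\sigma_T$ from $T$ to $T$ is given by $0\times T\subset\A^1_T$, the function $t$, and the projection. It commutes with morphisms of schemes.

A \emph{framed linear presheaf} is an additive presheaf $F$ on the category $\ZF_*(k)$. Thus $F$ takes finite disjoint unions to products, and each framed correspondence $\Phi$ induces a map $\Phi^*\colon F(Y)\to F(T)$, compatibly with composition and additively with respect to disjoint decompositions of $D$. The presheaf is \emph{quasi-stable} if all $\sigma_T^*$ are invertible.

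\emph{From now on $F$ is an $\A^1$-invariant quasi-stable framed linear presheaf over $k$.}

\subsection{Monic neighbourhoods}

\begin{definition}
Let $S$ be an irreducible affine essentially smooth scheme. A \emph{monic neighbourhood} $(C,f)$ over $S$ consists of a monic polynomial $f\in\calO(S)[t]$ of positive degree and an \'etale neighbourhood $\varphi\colon C\to\A^1_S$ of $Z=Z(f)$, with $C$ affine. We regard $t$ and $f$ also as functions on $C$.
\end{definition}

Let $S$ be smooth, and fix generators $y_1,\dots,y_m$ of the $\calO(S)[t]$-algebra $\calO(C)$. Suppose we are given a morphism $T\to S$ in $\Sm_k$, a function $g$ on $T\times_SC$, an open and closed subset $D\subset Z(g)$ finite over $T$, and an open subscheme $C'\subset C$ with $D\subset T\times_SC'$.

Embed $D$ in $\A^{1+m}_T$ by $(t,y_1,\dots,y_m)$. The graph of $(y_1,\dots,y_m)$ lifts $D$ along the \'etale morphism
\[
(T\times_SC')\times\A^m\to\A^1_T\times\A^m .
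\]
Let $Y_1,\dots,Y_m$ be the coordinates of $\A^m$. Near this lift, the functions $(g,Y_1-y_1,\dots,Y_m-y_m)$ and the projection to $C'$ define a framed correspondence $\Phi$ from $T$ to $C'$. Put
\begin{equation}\label{eq:transfer}
[g,D]=(\sigma_T^*)^{-m-1}\circ\Phi^*\colon F(C')\to F(T),\qquad [g]=[g,Z(g)].
\end{equation}

\begin{lemma}\label{lm:transfers}
The operators \eqref{eq:transfer} have the following properties.
\begin{enumerate}
\item They commute with base change in $T$ and in $S$, and with shrinking $C'$. Data over $T\times\A^1$ give the same operator at $\lambda=0$ and at $\lambda=1$.
\item $[g,D_1\amalg D_2]=[g,D_1]+[g,D_2]$.
\item Let $r\colon T\to C'$ be an $S$-morphism with graph $\Delta$, and put $\xi=r^*t$. If $g\equiv t-\xi$ modulo $\calI_\Delta^2$, then $\Delta$ is open and closed in $Z(g)$, and $[g,\Delta]=r^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claims (1) and (2) follow from the construction, because $F$ is $\A^1$-invariant and linear. In (3), the function $t-\xi$ generates $\calI_\Delta/\calI_\Delta^2$ since $\varphi$ is \'etale. So $g$ generates $\calI_\Delta$ near $\Delta$ by Nakayama's lemma. The equality $[g,\Delta]=r^*$ follows from Lemma \ref{lm:homotopies}.
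\end{proof}

\section{Excision on $\A^1_S$ and sheafification}\label{sect:excision}

\subsection{The Cauchy formula}
Let $(C,f)$ be a monic neighbourhood over a smooth $S$.

\begin{definition}\label{def:admissible}
A pair $(l,e)$, with $l\geq1$ and $e\in1+f\calO(C)$, is \emph{admissible} if
\[
Z(f^l+ue)\subset T\times_SC
\]
is finite over $T$ for every $S$-scheme $T$ and every $u\in\calO(T)[t]$ of degree at most $\deg f+1$.
\end{definition}

Admissible pairs exist by Lemma \ref{lm:admissible}, and they remain admissible after base change in $S$. Fix one, and put $U=C-Z(e)$. This is an open neighbourhood of $Z$.

Take $T=\A^1_S$, denote its coordinate by $\xi$, and put
\[
P=P_e=[f^l+(t-\xi)e].
\]
The function in brackets equals $t-\xi$ on $T\times_SZ$, so it has no zeros on $(\A^1_S-Z)\times_SZ$. Hence we get two maps, compatible with restriction:
\[
P\colon F(C)\to F(\A^1_S),\qquad P\colon F(C-Z)\to F(\A^1_S-Z).
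\]

\begin{lemma}\label{lm:Cauchy}
There is a homomorphism $R\colon F(C-Z)\to F(U)$ such that
\begin{align}
c&=\varphi^*P(c)-R(c|_{C-Z})&&\text{on }U,&&\text{for all }c\in F(C),\label{eq:Cauchy1}\\
a&=\varphi^*P(a)-R(a)&&\text{on }U-Z,&&\text{for all }a\in F(C-Z).\label{eq:Cauchy2}
\end{align}
\end{lemma}

\begin{proof}
We work on $U\times_SC$. The functions $t,f,e$ are taken from the second factor, and $\xi$ is the function $t$ of the first factor. Let $\Delta$ be the graph of the inclusion $U\to C$. Since $e\equiv1$ modulo $f$, there is a function $w$ with
\[
f^l+(t-\xi)e=(t-\xi)+fw .
\]
Since $\varphi$ is \'etale, the ring of functions on $Z(\calI_\Delta^2)$ is $\calO(U)[t]/(t-\xi)^2$, and $e$ is a unit in it. So there is $\theta\in\calO(U)[t]$ of degree at most one with $\theta e\equiv w$ modulo $\calI^2_\Delta$. Put
\[
g_\lambda=f^l+(t-\xi-\lambda f\theta)e=(t-\xi)+f\cdot(w-\lambda\theta e).
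\]
By the first expression, $Z(g_\lambda)$ is finite over $U\times\A^1$. By the second, $g_\lambda\equiv t-\xi$ modulo $f$, so the part of $Z(g_\lambda)$ over $(U-Z)\times\A^1$ maps to $C-Z$. Therefore $\varphi^*P=[g_0]=[g_1]$, both as maps $F(C)\to F(U)$ and as maps $F(C-Z)\to F(U-Z)$.

We have $g_1\equiv t-\xi$ modulo $\calI^2_\Delta$. By Lemma \ref{lm:transfers}(3), $Z(g_1)=\Delta\amalg D$, and $[g_1,\Delta]$ is the restriction map. Moreover,
\[
Z(g_1)\cap(U\times_SZ)=U\times_{\A^1_S}Z\subset\Delta,
\]
because $\varphi$ is an isomorphism over $Z$. Thus $D\subset U\times_S(C-Z)$, and $R=[g_1,D]$ is as required by Lemma \ref{lm:transfers}(2).
\end{proof}

\subsection{Excision}

\begin{proposition}\label{prop:excision}
Let $(C,f)$ be a monic neighbourhood over $S$.
\begin{enumerate}
\item If $c\in F(C)$ vanishes on $C-Z$, then it vanishes on an open neighbourhood of $Z$.
\item For any $a\in F(C-Z)$, there are an open neighbourhood $U\subset C$ of $Z$ and sections $b\in F(\A^1_S-Z)$, $c\in F(U)$ such that $a=\varphi^*b+c$ on $U-Z$.
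\item If $b\in F(\A^1_S-Z)$ and $\varphi^*b$ extends to $C$, then $b$ extends to $\A^1_S$.
\end{enumerate}
\end{proposition}

\begin{proof}
All the data descend to a smooth model of $S$, so we may assume that $S$ is smooth.

(1) Taking $u=(1-\lambda)(t-\xi)+\lambda$ in Definition \ref{def:admissible} gives $P(c)=[f^l+e](c)$. This is zero, because $f^l+e$ has no zeros on $Z$. Now apply \eqref{eq:Cauchy1}.

(2) This is \eqref{eq:Cauchy2}.

(3) Step 1) We deform $C$ to the trivial neighbourhood. Since $\calO(C)=\calO(S)[t]+f\calO(C)$, the generators $y_i$ may be chosen in $f\calO(C)$. Write $y_i=fQ_i(y_1,\dots,y_m)$ with polynomials $Q_i$ over $\calO(S)[t]$. Define an affine scheme $\calC\subset\A^1_{S\times\A^1}\times\A^m$ by
\[
Y_i=\lambda fQ_i(Y)\quad(1\leq i\leq m),\qquad
J:=\det\bigl(\delta_{ij}-\lambda f\,\partial Q_i/\partial Y_j\bigr)\neq0 .
\]
The projection $\calC\to\A^1_{S\times\A^1}$ is \'etale, and is an isomorphism over $Z(\lambda f)$. So $(\calC,f)$ is a monic neighbourhood over $S\times\A^1$, whose fibre at $\lambda=0$ is $\calC_0=\A^1_S$.

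The open subscheme of $C$ where $J|_{\lambda=1,\,Y=y}$ is invertible contains $Z$ and is a closed subscheme of the fibre $\calC_1$. It is also open in $\calC_1$, since both are \'etale over $\A^1_S$, and its complement does not meet $Z$. Hence the inverse image $b_1\in F(\calC_1-Z)$ of $b$ extends to $\calC_1$.

Choose an admissible pair $(l,e)$ for $\calC$, with fibres $(l,e_0)$ and $(l,e_1)$. Applying $P_e$ to the inverse image of $b$ gives a section of $F$ on $(\A^1_S-Z)\times\A^1$. Its values at $\lambda=0,1$ are $P_{e_0}(b)$ and $P_{e_1}(b_1)$, so these are equal. The latter extends to $\A^1_S$, because $b_1$ extends to $\calC_1$. Thus $P_{e_0}(b)$ extends to $\A^1_S$.

Step 2) We replace the polynomial $e_0\in\calO(S)[t]$ by $1$. Let $\tau$ be a variable and $N=\deg f+1$. By admissibility, $f^l+\tau t^Ne_0$ divides a monic polynomial in $t$ over the domain $\calO(S)[\tau]$, so its leading coefficient is a unit. It follows that $N+\deg e_0<l\deg f$, since otherwise this coefficient would have degree one in $\tau$.

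Consequently $(l,1+\lambda(e_0-1))$ is admissible for the trivial neighbourhood $\A^1_{S\times\A^1}$, as all the polynomials in Definition \ref{def:admissible} are then monic. So $P_1(b)=P_{e_0}(b)$ extends to $\A^1_S$. For the pair $(l,1)$ we have $U=\A^1_S$, and \eqref{eq:Cauchy2} reads $b=P_1(b)-R(b)$ with $R(b)\in F(\A^1_S)$. Hence $b$ extends.
\end{proof}

\subsection{The associated sheaf}

\begin{proposition}\label{prop:degree0}
The sheaf $M=F_\nis$ is $\A^1$-invariant, and $F(X_x)\to M(X_x)$ is an isomorphism for all $X\in\Sm_k$, $x\in X$.
\end{proposition}

\begin{proof}
We may assume that $X$ is irreducible. Put $K=k(X)$.

Step 1) \emph{Injectivity.} Suppose that $c\in F(X)$ vanishes on a dense open subscheme $X^\circ$. Then $c$ vanishes near any point $x$. Indeed, this is clear for $x\in X^\circ$, and otherwise it follows from Corollary \ref{cor:presentation} and Proposition \ref{prop:excision}(1). Hence $F(X_x)\to F(K)=M(K)$ is injective, and so is $F(X_x)\to M(X_x)$.

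Passing to the limit over \'etale neighbourhoods of $x$, we see that $M(X^h_x)=F(X^h_x)$ injects into the value at the generic point of $X^h_x$. Since $M$ is a sheaf, $M(X)\to M(K)$ is injective.

Step 2) \emph{Invariance.} Let $\mu\in M(\A^1_K)$. Outside some $Z=Z(f)$, with $f\in K[t]$ monic of positive degree, $\mu$ comes from a section $b\in F(\A^1_K-Z)$. Since $Z$ has finitely many points, on some affine \'etale neighbourhood $C$ of $Z$ it comes from a section $c\in F(C)$. The sections $c$ and $\varphi^*b$ agree at the generic points of the curve $C$. After deleting finitely many closed points of $C-Z$, they agree on $C-Z$.

By Proposition \ref{prop:excision}(3), $b$ comes from $F(\A^1_K)=F(K)$. By Step 1, $\mu$ then comes from $M(K)$. So a section of $M$ on $X\times\A^1$ that vanishes on $X\times0$ vanishes on $\A^1_K$, and is zero by Step 1. Thus $M(X\times\A^1)=M(X)$.

Step 3) \emph{Surjectivity.} We use induction on $\dim X_x$. Shrinking $X$, represent a given germ by $\mu\in M(X)$. On a dense open subscheme $X^\circ$ it comes from some $a\in F(X^\circ)$. If $x\in X^\circ$, in particular if $\dim X_x=0$, we are done. Otherwise take $(C,f)$ and $s\in S$ as in Corollary \ref{cor:presentation}, and write $a=\varphi^*b+c$ on $U-Z$ by Proposition \ref{prop:excision}(2).

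The sections $\mu-c$ on $U$ and $b$ on $\A^1_S-Z$ glue to an element of $M(\A^1_S)=M(S)$. Its germ at $s$ comes from $F(S_s)$, because $\dim S_s<\dim X_x$. So the germs of $\mu-c$ and of $\mu$ at $x$ come from $F(X_x)$.
\end{proof}

\section{Cohomologies with finite supports on $\A^1_V$}\label{sect:fin}

\begin{definition}
For a Nisnevich sheaf $M$ on $\Sm_k$ and an essentially smooth scheme $S$, put
\[
H^n_\fin(\A^1_S,M)=\varinjlim_ZH^n_Z(\A^1_S,M),
\]
where $Z$ runs over the closed subschemes of $\A^1_S$ finite over $S$. If $S$ is affine, the subschemes $Z(f)$ with $f$ monic are cofinal.
\end{definition}

In this section $V=X^h_x$, where $X\in\Sm_k$. For a closed point $z$ of the fibre $\A^1_x$, put
\[
W_z=(\A^1_V)^h_z=(\A^1_X)^h_z .
\]
The fibre of $W_z$ over $x$ is the spectrum of a discrete valuation ring. Let $W'_z$ be the local scheme of $W_z$ at the generic point of this fibre. It is a filtered limit of local schemes $Y_y$, where $Y$ is \'etale over $\A^1_X$ and $y$ lies over the generic point of $\A^1_x$. For all of them
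\begin{equation}\label{eq:dim}
\dim Y_y=\dim V .
\end{equation}

\begin{lemma}\label{lm:fin}
For any Nisnevich sheaf $M$ on $\Sm_k$, the boundary maps give isomorphisms
\[
H^n_\fin(\A^1_V,M)\cong
\begin{cases}
\bigoplus_z\coker\bigl(M(W_z)\to M(W'_z)\bigr),&n=1,\\[2pt]
\bigoplus_zH^{n-1}(W'_z,M),&n\geq2.
\end{cases}
\]
\end{lemma}

\begin{proof}
Since $V$ is henselian, a closed subscheme $Z\subset\A^1_V$ finite over $V$ is a disjoint union of henselian local schemes $Z_z$, indexed by the points $z\in Z\cap\A^1_x$. The scheme $W_z$ is the limit of the affine \'etale neighbourhoods of $Z_z$. So restriction gives an isomorphism
\[
H^n_Z(\A^1_V,M)\cong\bigoplus_zH^n_Z(W_z,M),
\]
natural in $Z$, where the summands with $z\notin Z$ are zero. The higher cohomologies of $W_z$ vanish. By the long exact sequence with supports, it remains to show that
\begin{equation}\label{eq:Weierstrass}
W'_z=\varprojlim_{f\text{ monic}}\bigl(W_z-Z(f)\bigr).
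\end{equation}

By definition, $W'_z$ is obtained by inverting all $g\in\calO(W_z)$ that are nonzero on the fibre over $x$. Monic polynomials are among them. Conversely, let $g$ be such a function with $g(z)=0$. It is defined on an \'etale $\A^1_V$-scheme, where $Z(g)$ is quasi-finite over $V$ at $z$. The local ring of $Z(g)$ at $z$ is therefore finite over $\calO(V)$ \cite[18.5.11]{EGA}. Hence it is henselian and equals $\calO(W_z)/(g)$. So $t$ satisfies a monic equation in this ring, that is, $g$ divides a monic polynomial. This proves \eqref{eq:Weierstrass}.
\end{proof}

\begin{proposition}\label{prop:degree1}
For $M=F_\nis$, the map $H^1_\fin(\A^1_V,M)\to H^1(\A^1_V,M)$ is zero.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:degree0}, $M(W'_z)=F(W'_z)$. So by Lemma \ref{lm:fin} and \eqref{eq:Weierstrass}, the source is generated by the boundaries $\partial a$ of sections $a\in F(W_z-Z)$, where $Z=Z(f)$ contains $z$ and $f$ is monic. By Hensel's lemma we may discard a factor of $f$ invertible on $W_z$ and assume that $Z=Z_z$. Then $a$ is defined on $C-Z$ for a monic neighbourhood $(C,f)$ over $V$.

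By Proposition \ref{prop:excision}(2), there is $b\in F(\A^1_V-Z)$ such that $\partial a=\partial b$ in $H^1_Z(W_z,M)=H^1_Z(\A^1_V,M)$. The class $\partial b$ maps to zero in $H^1(\A^1_V,M)$.
\end{proof}

\section{Finite support criterion for strict invariance}\label{sect:criterion}

This section uses only Lemma \ref{lm:fin} and the presentation lemma. Throughout it, $M$ is an $\A^1$-invariant Nisnevich sheaf on $\Sm_k$ such that
\begin{equation}\label{eq:hyp}
H^1_\fin(\A^1_V,M)\to H^1(\A^1_V,M)\quad\text{is zero for all }V=X^h_x,\ X\in\Sm_k .
\end{equation}
For $d\geq0$, consider the statement
\begin{equation}
H^n(X_x,M)=0\quad\text{for all }n>0,\ X\in\Sm_k,\ x\in X\text{ with }\dim X_x\leq d.\tag{$\mathrm L_d$}
\end{equation}

\begin{lemma}\label{lm:constant}
Assume $(\mathrm L_d)$. Let $S$ be a smooth scheme or a local scheme of one, with $\dim S\leq d$, and let $q\colon\A^1_S\to S$ be the projection. Then for each $n$, the image of $H^n_\fin(\A^1_S,M)$ in $H^n(\A^1_S,M)$ is contained in $q^*H^n(S,M)$.
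\end{lemma}

\begin{proof}
Let $I$ be an injective resolution of $M$ on the small Nisnevich site of $\A^1_S$, and put $B=q_*I$. Let $A\subset B$ be the subcomplex of sheaves associated with
\[
U\mapsto\bigcup_Z\Gamma_Z(\A^1_U,I),\qquad Z\subset\A^1_U\text{ finite over }U .
\]
For $U$ \'etale over $S$ and $u\in U$, the stalk of $\calH^n(A)\to\calH^n(B)$ at $V=U^h_u$ is the map $H^n_\fin(\A^1_V,M)\to H^n(\A^1_V,M)$. Here $\dim V\leq d$. So Lemma \ref{lm:fin}, \eqref{eq:dim} and $(\mathrm L_d)$ give $\calH^n(A)=0$ for $n\geq2$.

Since $M$ is $\A^1$-invariant, $\calH^0(B)=M$. Hence $B/M$ has cohomology sheaves only in degrees at least one, and $\calH^1(B/M)=\calH^1(B)$. In the derived category of Nisnevich sheaves on $S$ we therefore have
\[
\Hom(A,B/M)=\Hom\bigl(\calH^1(A),\calH^1(B)\bigr).
\]
By \eqref{eq:hyp}, the morphism $A\to B/M$ is zero in this category. So the image of $\mathbb H^n(S,A)$ in $\mathbb H^n(S,B)=H^n(\A^1_S,M)$ is contained in the image of $H^n(S,M)$. Finally, a class with finite support is represented by a cocycle of $A(S)$, and so it comes from $\mathbb H^n(S,A)$.
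\end{proof}

\begin{theorem}\label{th:criterion}
Let $M$ be an $\A^1$-invariant Nisnevich sheaf on $\Sm_k$ satisfying \eqref{eq:hyp}. Then for all $X\in\Sm_k$ and $n\in\mathbb Z$, the canonical maps
\[
H^n_\zar(X,M)\to H^n(X,M)\to H^n(X\times\A^1,M)
\]
are isomorphisms.
\end{theorem}

\begin{proof}
We may assume that $X$ is irreducible.

Step 1) We prove $(\mathrm L_d)$ for all $d$. The statement $(\mathrm L_0)$ holds because fields are henselian. Assume $(\mathrm L_d)$, and let $\dim X_x=d+1$ and $n>0$. Shrinking $X$, represent a given class on $X_x$ by $\alpha\in H^n(X,M)$. It vanishes on a dense open subscheme $X^\circ$, and we may assume that $x\notin X^\circ$. Take $(C,f)$ and $s\in S$ as in Corollary \ref{cor:presentation}, so that $\dim S_s=d$.

The class $\alpha|_C$ lifts to $H^n_Z(C,M)=H^n_Z(\A^1_S,M)$. Thus $\alpha|_C=\varphi^*\beta$ for a class $\beta\in H^n(\A^1_S,M)$ with finite support. By Lemma \ref{lm:constant}, the restriction of $\beta$ to $\A^1_{S_s}$ comes from $H^n(S_s,M)$, which is zero by $(\mathrm L_d)$. Since $X_x\to\A^1_S$ factors through $\A^1_{S_s}$, we get $\alpha|_{X_x}=0$.

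So $(\mathrm L_d)$ holds for all $d$, and Lemma \ref{lm:constant} applies in every dimension. The Leray spectral sequence of $X_\nis\to X_\zar$ now gives the first isomorphism.

Step 2) Denote the factor $\A^1$ in the statement by $L$, to distinguish it from the line in the presentation lemma. Since $M$ is $\A^1$-invariant, it suffices to show that its higher direct images along $X\times L\to X$ vanish. In other words, for all $X$, $x\in X$ and $n>0$, we must show that each $\alpha\in H^n(X\times L,M)$ vanishes on $X^h_x\times L$.

Put $K=k(X)$. Any class in $H^n(L_K,M)$ vanishes at the generic point, so it has finite support, and it is zero by Lemma \ref{lm:constant} for $\Spec K$. Hence $\alpha$ vanishes on $X^\circ\times L$ for a dense open subscheme $X^\circ$. We may assume that $x\notin X^\circ$, and again take $(C,f)$ and $s\in S$ as in Corollary \ref{cor:presentation}. Then $\alpha|_{C\times L}$ is the image of a class
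\[
\gamma\in H^n_{Z\times L}(\A^1_{S\times L},M)=H^n_{Z\times L}(C\times L,M).
\]

Over $S^h_s$ the scheme $Z$ is a disjoint union of local schemes, and none of them meets both of the sections $t=0$ and $t=1$. Replace $S$ by a suitable \'etale $S$-scheme with a point over $s$ having the same residue field, and replace $C$, $Z$, $\gamma$ by their base changes. Then $X^h_x\to X$ still factors through $C$, and $Z=Z_0\amalg Z_1$ with $Z_i$ disjoint from the section $t=i$. Write $\gamma=\gamma_0+\gamma_1$ accordingly.

By Lemma \ref{lm:constant} for $S\times L$, the image of $\gamma_i$ in $H^n(\A^1_{S\times L},M)$ is pulled back from $S\times L$. It vanishes along the section $t=i$, so it is zero. Hence $\alpha$ vanishes on $C\times L$, and therefore on $X^h_x\times L$.
\end{proof}

\section{Strict homotopy invariance}\label{sect:main}

\begin{theorem}\label{th:main}
Let $F$ be an $\A^1$-invariant quasi-stable framed linear presheaf over a field $k$, and let $n\in\mathbb Z$.
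\begin{enumerate}
\item The presheaf $H^n_\nis(-,F_\nis)$ on $\Sm_k$ is $\A^1$-invariant.
\item The canonical map $H^n_\zar(-,F_\zar)\to H^n_\nis(-,F_\nis)$ is an isomorphism. In particular, $H^n_\zar(-,F_\zar)$ is $\A^1$-invariant.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:degree0}, the sheaf $F_\nis$ is $\A^1$-invariant, and $F_\zar\to F_\nis$ is an isomorphism on Zariski stalks, hence an isomorphism. By Proposition \ref{prop:degree1}, $F_\nis$ satisfies \eqref{eq:hyp}. Both claims now follow from Theorem \ref{th:criterion}.
\end{proof}

\begin{corollary}[of Theorem \ref{th:criterion}]\label{cor:Morel}
Let $k$ be any field and $M$ a Nisnevich sheaf of abelian groups on $\Sm_k$. If $H^n(-,M)$ is $\A^1$-invariant for $n=0,1$, then it is $\A^1$-invariant for all $n$.
\end{corollary}

\begin{proof}
For $V=X^h_x$ we have $H^1(\A^1_V,M)=H^1(V,M)=0$, so \eqref{eq:hyp} holds.
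\end{proof}

\appendix

\section{The presentation lemma}

The following result is \cite[Lemma 3.1]{Gab} and \cite[Theorem 3.1.1]{CHK} for infinite fields, which include all imperfect ones. For finite fields it is \cite[Theorem 1.1, Remark 1.3]{HK}.

\begin{theorem}\label{th:Gabber}
Let $X$ be an irreducible smooth affine scheme over a field $k$, $Y\subset X$ a principal divisor, and $x\in Y$. There are an open neighbourhood $X'$ of $x$, an open subscheme $S\subset\A^{\dim X-1}_k$, and an \'etale morphism $\varphi\colon X'\to\A^1_S$ such that $Y'=Y\cap X'$ is finite over $S$, $\varphi|_{Y'}$ is a closed immersion, and $\varphi^{-1}(\varphi(Y'))=Y'$.
\end{theorem}

\begin{corollary}\label{cor:presentation}
Let $X\in\Sm_k$ be irreducible, $X^\circ\subset X$ a dense open subscheme, and $x\in X-X^\circ$. Then some open neighbourhood $C$ of $x$ is part of a monic neighbourhood $(C,f)$ over a smooth scheme $S$, with $x\in Z$ and $C-Z\subset X^\circ$. The image $s\in S$ of $x$ satisfies $\dim S_s=\dim X_x-1$.
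\end{corollary}

\begin{proof}
Shrink $X$ to an affine scheme, apply Theorem \ref{th:Gabber} to a principal divisor containing $X-X^\circ$, and shrink $S$ to an affine neighbourhood of $s$. Each irreducible component of $\varphi(Y')$ is finite and surjective over the normal scheme $S$, so it is cut out by the monic minimal polynomial of $t$. Let $f$ be the product of these polynomials. Over $Z=Z(f)$ the morphism $\varphi$ is \'etale and induces an isomorphism of reduced schemes, so it is an isomorphism.

The scheme $X'$ is quasi-affine, so it is open in an affine $S$-scheme. In the latter $Z$ is closed, being finite over $S$. Inverting a function equal to $1$ on $Z$ and to $0$ outside $X'$, we get an affine open subscheme $C$ with $Z\subset C\subset X'$. The last claim holds because $C\to S$ is a smooth curve and $x$ is closed in its fibre.
\end{proof}

\section{Line bundles and admissible pairs}

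The stabilisation of $H^1$ used below is the device from the proof of the Nakai--Moishezon criterion \cite[V, Theorem 1.10]{Har}.

\begin{lemma}\label{lm:admissible}
Any monic neighbourhood $(C,f)$ over $S$ has an admissible pair.
\end{lemma}

\begin{proof}
Embed $C$ in $\A^{1+m}_S$ by $(t,y_1,\dots,y_m)$, and let $\overline C$ be its scheme-theoretic closure in $\PP^{1+m}_S$. The hyperplane at infinity cuts out an effective Cartier divisor $C_\infty$ with complement $C$, and $t$ is a section of $\calO(C_\infty)$. Being finite over $S$, the scheme $Z$ is closed in $\overline C$. So it is an effective Cartier divisor disjoint from $C_\infty$. Put
\[
\calL_l=\calO\bigl(lZ-(\deg f+2)C_\infty\bigr).
\]
Since $Z$ is affine, there are exact sequences
\[
\Gamma(\overline C,\calL_l)\to\Gamma(Z,\calL_l|_Z)\to H^1_\zar(\overline C,\calL_{l-1})\to H^1_\zar(\overline C,\calL_l)\to0 .
\]
The $\calO(S)$-module $H^1_\zar(\overline C,\calL_0)$ is noetherian, so the surjections on the right are isomorphisms for large $l$. For such $l$, the generator $f^{-l}$ of $\calL_l|_Z$ lifts to some $h\in\Gamma(\overline C,\calL_l)$. Put $e=f^lh|_C\in1+f\calO(C)$.

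Let $T$ and $u$ be as in Definition \ref{def:admissible}. Then $uh$ is a section of the inverse image of $\calO(lZ-C_\infty)$ on $T\times_S\overline C$. Hence $1+uh$, as a section of the inverse image of $\calO(lZ)$, has no zeros on $T\times_SC_\infty$. Its vanishing locus is therefore $Z(f^l+ue)\subset T\times_SC$. This scheme is both projective and affine over $T$, so it is finite.
\end{proof}

\section{Two framed homotopies}

The homotopies below are of a standard kind; compare \cite{GP,Gar}.

\begin{lemma}\label{lm:homotopies}
Under the assumptions of Lemma \ref{lm:transfers}(3), the correspondence $\Phi$ that defines $[g,\Delta]$ is joined to $r\circ\sigma_T^{m+1}$ by two framed $\A^1$-homotopies.
\end{lemma}

\begin{proof}
On $(T\times_SC')\times\A^m\times\A^1$ consider the functions
\[
(1-\lambda)(t-\xi)+\lambda g,\quad Y_1-\lambda y_1,\ \dots,\ Y_m-\lambda y_m .
\]
The first is congruent to $t-\xi$ modulo $\calI^2_\Delta$. So the section $(r,\lambda r^*y_1,\dots,\lambda r^*y_m)$ over $T\times\A^1$ is open and closed in their common zero set. Take its image in $\A^{1+m}_{T\times\A^1}$ as the support, and the projection to $C'$ as the morphism. This is a homotopy between $\Phi$ and the correspondence $\Psi$ given by the functions $(t-\xi,Y_1,\dots,Y_m)$ near $\Delta\times0$.

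Next, let $E\to\A^1_{T\times\A^1}$ be the base change of $C'\to\A^1_S$ along the $S$-morphism
\[
\A^1_{T\times\A^1}\to\A^1_S,\qquad t\mapsto\xi+\lambda(t-\lambda\xi).
\]
On the section $t=\lambda\xi$ this morphism equals $\varphi\circ r$, so $r$ lifts that section to $E$. Near the lift, the functions $(t-\lambda\xi,Y_1,\dots,Y_m)$ on $E\times\A^m$ and the projection to $C'$ define a homotopy. At $\lambda=1$ it is $\Psi$. At $\lambda=0$ the scheme $E$ becomes $(T\times_{\A^1_S}C')\times\A^1$. It contains $T\times\A^1$, embedded by $r$, as an open and closed subscheme, so the correspondence is $r\circ\sigma_T^{m+1}$.
\end{proof}

\end{document}
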